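\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{A sharp plank theorem for discs with holes of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\1}{\mathbf{1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{ex}[equation]{Example}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
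Planks covering the unit disc have total width at least $2$. We prove that this bound survives the removal of any set of small area, whatever its shape, provided that the set stays away from the boundary. More precisely, there is an absolute constant $c>0$ such that if planks of total width less than $2$ cover the collar $\{1-t\le |z|\le 1\}$, then the uncovered part $U$ of the disc satisfies
\[ |U|\ge c\,t^{3/2}. \]
The exponent $3/2$ is sharp. No assumption is made on the diameter of $U$, or on the number of its components. The special case of one small concentric hole is the annulus conjecture of A.~Bezdek. The proof is based on a rigidity estimate for almost-tilings by planks, which we derive from the weak $(1,1)$ bound for the Beurling transform.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the effect of holes on Tarski's plank problem. A \emph{plank} of width $w>0$ is the closed region between two parallel lines in $\R^2$ at distance $w$. We write $\D$ for the closed unit disc, $B(r)$ for the open disc of radius $r$ centred at the origin, and $|E|$ for the Lebesgue measure of $E$. Families of planks are finite, unless otherwise stated. Our starting point is the following question.

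\begin{question}\label{q}
Let $0<t<1$. Assume that a family of planks of total width less than $2$ covers the collar $\D\setminus B(1-t)$. How small can the area of the uncovered part of $\D$ be?
\end{question}

The uncovered part is non-empty by the classical argument of Moese and Tarski \cite{Ta}, later superseded by Bang's theorem \cite{Ba} for all convex bodies. The argument uses the measure
\begin{equation}\label{sigma}
d\sigma(z)=\frac{\1_{B(1)}(z)\,dz}{\pi\sqrt{1-|z|^2}},
\end{equation}
whose orthogonal projection to every line through the origin is Lebesgue measure on $[-1,1]$. Thus $\sigma(\D)=2$, while a plank of width $w$ has measure at most $w$.

This gives no positive lower bound in Question \ref{q}, because the total width may be arbitrarily close to $2$. Nor can $\sigma$ be traded for a measure which avoids a given open hole. If a measure on $\D$ has mass $2$, and gives every plank mass at most its width, then it has the same projections as $\sigma$, and therefore equals $\sigma$. Nevertheless, there is a gap.

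\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following property. Let $0<t<1$, and assume that a family of planks of total width less than $2$ covers $\D\setminus B(1-t)$. Then the set $U\subset\D$ of uncovered points satisfies
\[ \sigma(U)\ge ct \quad\text{and}\quad |U|\ge ct^{3/2}. \]
\end{thm}

Both estimates have the right order as $t\to0$, so Theorem \ref{main} answers Question \ref{q} up to the value of the constant.

\begin{ex}\label{ex}
Let $t>0$ be small, and write $z=(x,y)$. The planks $\{-1\le y\le 1-105t\}$ and $\{1-100t\le y\le1\}$ have total width $2-5t$, and they cover $\D$ apart from a strip $\Sigma$ of width $5t$. If $z\in\Sigma$ and $1-t\le|z|\le1$, then the angle $\alpha$ between $z$ and $(0,1)$ satisfies
\[ 1-105t\le\cos\alpha\le1-99t. \]
This confines $\alpha$ to an interval of length $(\sqrt{210}-\sqrt{198}+o(1))\sqrt t<\sqrt t$. Since $(1-t)\cos(\sqrt t/2)\ge1-2t$, the points in question with $x>0$ lie in one plank of the form $\{1-2t\le z\cdot n\le1\}$, and the same holds for $x<0$. The four planks have total width $2-t$ and cover the collar. They leave uncovered a subset of $\Sigma\cap\D$, so $\sigma(U)\le5t$ and $|U|\le150t^{3/2}$.
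\end{ex}

\begin{remark}
We have made no attempt to compute $c$, and the value produced by the proof is very small. In particular, we do not determine the largest admissible radius in Corollary \ref{annulus} below. It is at most $2/3$. Indeed, three planks of width $1-r/2$ cover the part of $\D$ outside an equilateral triangle inscribed in $\partial B(r)$.
\end{remark}

\subsection{Applications}
Plank coverings of sets with holes were studied by A.~Bezdek \cite{Be}. He conjectured that removing a sufficiently small concentric disc from $\D$ does not decrease the total width needed to cover it, and he proved an analogous statement for the square. White and Wisewell \cite{WW} characterised the polygons from which a small homothetic copy can be removed in this sense; see also Zhang and Ding \cite{ZD}, and the survey \cite{Ve}. These results concern a hole of prescribed shape and small diameter. Theorem \ref{main} shows that, in the disc, it is enough for the area to be small.

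\begin{cor}\label{holes}
There is an absolute constant $c>0$ such that the following holds. Let $0<t<1$, and let $H\subset B(1-t)$ be a measurable set with $|H|\le ct^{3/2}$. Then every finite or countable family of planks covering $\D\setminus H$ has total width at least $2$.
\end{cor}

For instance, $H$ may be a union of any number of discs in $B(1-t)$ with $\sum_i\pi r_i^2\le ct^{3/2}$, or a thin neighbourhood of a long curve, or a dense open subset of $B(1-t)$. This freedom, together with the sharp dependence on $t$, is the main point of the paper. Bezdek's conjecture is the simplest special case.

\begin{cor}\label{annulus}
There is $r>0$ such that planks covering $\D\setminus B(r)$ have total width at least $2$.
\end{cor}

\subsection{Outline of the paper}
Section \ref{s:prelim} contains notation and two classical estimates. If Theorem \ref{main} fails, then the planks almost tile the disc: most points are covered exactly once. Section \ref{s:rigid} studies such almost-tilings locally. We first show that the planks have a dominant direction. This is a relative of the geometric rigidity theorem of Friesecke, James and M\"uller \cite{FJM}, and of its weak type version by Conti, Dolzmann and M\"uller \cite{CDM}, although we give a direct proof. Under point-line duality, it is also reminiscent of the theorem of Chang, D\k{a}browski, Orponen and Villa \cite{CDOV} on sets with nearly maximal Favard length. We then iterate the estimate in thinner and thinner parallelograms. The outcome is that the nearly parallel planks cover most of \emph{every} transversal line.

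Theorem \ref{main} is proved in Section \ref{s:gap}. There we replace $\sigma$ by a density $\varphi$ which lives on the collar, and has mass at least $2$. As we saw above, the integrals of $\varphi$ over lines cannot all be at most $1$. However, $\varphi$ is adapted to the given planks, so that this essentially holds for the lines which follow the dominant direction. The other lines are too inefficient to matter, by the results of Section \ref{s:rigid}. The corollaries are deduced in Section \ref{s:appl}.

\section{Preliminaries}\label{s:prelim}

The notation $A\lesssim B$ means that $A\le CB$ for an absolute constant $C$, and $A\sim B$ means $A\lesssim B\lesssim A$. Any further dependence is shown by a subscript. We identify $\R^2$ with $\C$, and write $z=(x,y)$. We use the letter $\sigma$ also for the density in \eqref{sigma}.

Fix planks $P_j=\{c_j\le z\cdot n_j\le c_j+w_j\}$, $1\le j\le J$, where $|n_j|=1$. Let $\omega_j$ be the direction of the boundary lines of $P_j$. The \emph{slope of $P_j$} is the slope of $\omega_j$, and vertical lines have infinite slope. Write
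\[ m:=\sum_j\1_{P_j}\quad\text{and}\quad W:=\sum_jw_j. \]
The plank $P_j$ is the union of the lines $\{z\cdot n_j=s\}$, $s\in[c_j,c_j+w_j]$. Lebesgue measure in the variable $s$ gives a measure on these lines. Summing over $j$, we obtain a measure $\Lambda$ of total mass $W$ on the set of all lines. For a Borel family $\calF$ of lines, let $m_\calF(z)$ be the number of indices $j$ such that $z\in P_j$, and the line through $z$ with direction $\omega_j$ lies in $\calF$. Writing $\calR\psi(L):=\int_L\psi\,d\mathcal H^1$, Fubini's theorem gives
\begin{equation}\label{fubini}
\int\psi\,m_\calF\,dz=\int_\calF\calR\psi\,d\Lambda,\qquad\psi\ge0.
\end{equation}
Note that $\calR\sigma(L)=1$ for all lines $L$ meeting $B(1)$.

Let $Q_0:=[-1,1]^2$. A \emph{parallelogram} is a set $T=A(Q_0)$, where $A$ is an invertible affine map. We set
\[ T^\circ:=A(\tfrac9{10}Q_0)\quad\text{and}\quad\delta(T):=\frac1{|T|}\int_T|m-1|\,dz. \]
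For two directions $\omega,\omega'$, let $\angle_T(\omega,\omega')\in[0,\pi/2]$ be the angle between their preimages under $A$. Suppose that
\[ T=\{|x-x_0|\le h,\ |y-\ell(x)|\le r\}, \]
where $\ell$ is an affine function of slope $a$. Then the \emph{$T$-slope} of a direction of slope $b$ is $(b-a)h/r$. The following fact will be used without further mention. If $\omega$ has $T$-slope in $[-1,1]$, and either the same holds for $\omega'$ or $\angle_T(\omega,\omega')\le\tfrac1{10}$, then $\angle_T(\omega,\omega')$ is comparable to the difference of the two $T$-slopes.

We need two classical results. The Beurling transform $\mathcal S$ is an isometry of $L^2(\C)$ which satisfies $\bar\partial\mathcal Sv=\partial v$ in the sense of distributions. It is a Calder\'on-Zygmund operator, so
\begin{equation}\label{weak}
|\{|\mathcal Sv|>\lambda\}|\lesssim\|v\|_{L^1}/\lambda,\qquad v\in L^1\cap L^2,\ \lambda>0,
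\end{equation}
see \cite[Chapter 4]{AIM}. Secondly, if $u$ is harmonic in a disc $B$ with centre $z$, then
\begin{equation}\label{FS}
|u(z)|^{1/2}\lesssim\frac1{|B|}\int_B|u|^{1/2}.
\end{equation}
This goes back to Hardy and Littlewood, see \cite[Section 9, Lemma 2]{FS}.

\section{Rigidity of almost-tilings}\label{s:rigid}

The results of this section hold for an arbitrary finite family of planks. Their widths do not appear in the statements, so we are free to apply affine maps.

\subsection{The dominant direction}

\begin{proposition}\label{rigid}
There is an absolute constant $\delta_0\in(0,\tfrac15]$ such that the following holds. If $T$ is a parallelogram with $\delta(T)\le\delta_0$, then there is a direction $\omega_T$ such that
\begin{equation}\label{eq:rigid}
\sum_{j\,:\,\angle_T(\omega_j,\omega_T)>\lambda}|P_j\cap T^\circ|\lesssim\frac{\delta(T)}{\lambda}\,|T|,\qquad\lambda>0.
\end{equation}
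\end{proposition}

\begin{proof}
We may assume that $T=Q_0$ and $\lambda\le\pi/2$. Write $\delta:=\delta(Q_0)$, view the normals $n_j$ as complex numbers, and set
\[ g:=\sum_j\bar n_j^2\,\1_{P_j}. \]
If $F(z)=f(z\cdot n)$ with $|n|=1$, then $\partial F=\tfrac12\bar nf'(z\cdot n)$ and $\bar\partial F=\tfrac12nf'(z\cdot n)$, so $\bar\partial(\bar n^2F)=\partial F$. It follows that $\bar\partial g=\partial m$ in the sense of distributions. Therefore
\[ h:=g-\mathcal S\big((m-1)\1_{Q_0}\big) \]
is holomorphic in the interior of $Q_0$. By \eqref{weak},
\begin{equation}\label{gh}
|\{|g-h|>s\}|\lesssim\delta/s,\qquad s>0.
\end{equation}
The function $m$ is integer-valued, $|g|\le m$, and $|g|=1$ on $\{m=1\}$. Hence $||g|-1|\le|m-1|$ everywhere. Together with \eqref{gh}, this yields $|\{z\in Q_0:||h(z)|-1|>s\}|\lesssim\delta/s$ for all $s>0$, and consequently
\begin{equation}\label{half}
\int_{Q_0}\big||h|-1\big|^{1/2}\lesssim\delta^{1/2}.
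\end{equation}
Since $|h|^{1/2}$ is subharmonic, we get $|h|\lesssim1$ on $0.99Q_0$, and then $|h'|\lesssim1$ on $0.98Q_0$. If $\delta_0$ is small enough, this Lipschitz bound and \eqref{half} force $\tfrac12\le|h|\le\tfrac32$ on $0.97Q_0$. There $u:=\log|h|$ is harmonic, and $|u|\sim||h|-1|$. By \eqref{FS} and \eqref{half}, we have $|u|\lesssim\delta$ on $0.95Q_0$. Thus $|h'/h|=|\nabla u|\lesssim\delta$ on $Q_0^\circ$. We conclude that there is a unit complex number $n$ with
\[ |h-\bar n^2|\le C\delta\quad\text{on }Q_0^\circ. \]

Let $\omega_T$ be the direction perpendicular to $n$. The set $\{m\ge2\}$ contributes at most $2\int_{Q_0}|m-1|\lesssim\delta/\lambda$ to the sum in \eqref{eq:rigid}. The set $\{m=1\}$ contributes at most $4$, which suffices if $\lambda<2C\delta$. Suppose then that $\lambda\ge2C\delta$. If $z\in P_j\cap Q_0^\circ$, $m(z)=1$ and $\angle(\omega_j,\omega_T)>\lambda$, then
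\[ |g(z)-\bar n^2|=2\sin\angle(\omega_j,\omega_T)>\lambda, \]
so $|g(z)-h(z)|>\lambda/2$. Now \eqref{eq:rigid} follows from \eqref{gh}.
\end{proof}

We fix one such direction $\omega_T$ for every $T$ with $\delta(T)\le\delta_0$, and call it the \emph{dominant direction} of $T$. Overlapping parallelograms have nearly the same dominant direction.

\begin{lemma}\label{compat}
Let $0<\delta\le\delta_0$ and $0<\gamma\le1$.
\begin{enumerate}
\item If $\delta(T),\delta(T')\le\delta$ and $|T^\circ\cap T'^\circ|\ge\gamma\max\{|T|,|T'|\}$, then $\angle_T(\omega_T,\omega_{T'})\lesssim_\gamma\delta$.
\item If $\delta(T)\le\delta$, then some plank $P_j$ meets $T$ and satisfies $\angle_T(\omega_j,\omega_T)\lesssim\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that $T=Q_0$. The convex set $T\cap T'$ has area at least $4\gamma$, so it contains a disc of radius $\gtrsim\gamma$. Since also $|T'|\le4/\gamma$, we have $\angle_{T'}\sim_\gamma\angle_T$. The claim is trivial if $\delta>\gamma/4$, so assume the opposite. Write $M:=\max\{|T|,|T'|\}$. The uncovered part of $T$ has area at most $\gamma M/4$. Apply \eqref{eq:rigid} to $T$ and $T'$ with $\lambda=C\delta/\gamma$, where $C$ is so large that both sums are at most $\gamma M/4$. It follows that some point of $T^\circ\cap T'^\circ$ lies in a plank $P_j$ with
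\[ \angle_T(\omega_j,\omega_T)\le\lambda\quad\text{and}\quad\angle_{T'}(\omega_j,\omega_{T'})\le\lambda. \]
This proves (1). The same argument with $T'=T$ and $\gamma=0.81$ gives (2).
\end{proof}

\subsection{Gaps along transversal lines}
Proposition \ref{rigid} says that the nearly parallel planks miss only a set of small area. We need to know that this set cannot accumulate on any single transversal line.

\begin{proposition}\label{gaps}
There are absolute constants $C_0\ge1$ and $\lambda_0\in(0,\delta_0]$ with the following property. Let $0<\lambda\le\lambda_0$. Assume that $\delta(Q_0)\le\lambda$, and that $\omega_{Q_0}$ has slope in $[-\lambda,\lambda]$. Let $V$ be the set of points in $[-2,2]\times[-\tfrac14,\tfrac14]$ which lie in no plank of slope in $[-C_0\lambda,C_0\lambda]$. If $L$ is a line whose slope has absolute value at least $2C_0\lambda$, then
\[ |\{y:(x,y)\in V\cap L\text{ for some }x\}|\lesssim\delta(Q_0)/\lambda. \]
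\end{proposition}

\begin{proof}
We attach to each $z=(x_z,y_z)\in V$ a thin parallelogram in which the planks fail to almost tile. Let $r_k:=2^{-k-1}$ and $a_0:=0$. Given $a_k$, set
\[ \ell_k(x):=y_z+a_k(x-x_z)\quad\text{and}\quad T_k:=\{|x|\le1,\ |y-\ell_k(x)|\le r_k\}. \]
If $\delta(T_k)>\lambda$, we stop. Otherwise, let $a_{k+1}$ be the slope of $\omega_{T_k}$. We claim that, as long as the construction continues,
\begin{equation}\label{step}
|a_{k+1}-a_k|\le C_1\lambda r_k\quad\text{and}\quad T_{k+1}\subset T_k\subset Q_0,
\end{equation}
where $C_1$ is absolute. For $k=0$, the slope estimate follows from Lemma \ref{compat}(1) applied to $T_0$ and $Q_0$, since $T_0\subset Q_0$ and $T_0^\circ\subset Q_0^\circ$. Assume that it holds for some $k$. If $3C_1\lambda_0\le\tfrac14$, then $|\ell_{k+1}-\ell_k|\le r_{k+1}/2$ on $[-1,1]$. Hence $T_{k+1}\subset T_k$ and $T_{k+1}^\circ\subset T_k^\circ$. If we do not stop at $k+1$, then Lemma \ref{compat}(1) applies to $T_{k+1}$ and $T_k$ with an absolute value of $\gamma$. Since $\omega_{T_k}$ has $T_{k+1}$-slope zero, this gives $|a_{k+2}-a_{k+1}|\lesssim\lambda r_{k+1}$, with a constant independent of $C_1$. This proves \eqref{step}. In particular, $|a_k|\le C_1\lambda$ for all $k$.

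The construction has to stop. Otherwise, by Lemma \ref{compat}(2) and \eqref{step}, for every $k$ there would be a plank meeting $T_k$ whose slope differs from $a_k$ by at most $C\lambda r_k$. Such a plank passes within distance $\lesssim r_k$ of $z$. Its slope lies in $[-C_0\lambda,C_0\lambda]$, provided that we choose $C_0:=C_1+C$. There are only finitely many planks, and they are closed, so one of these would contain $z$. This contradicts $z\in V$.

Let $T_z$ be the parallelogram at which we stop, and let $r_z$, $\ell_z$ and $a_z$ be the associated parameters. Then
\begin{equation}\label{stop}
T_z\subset Q_0\quad\text{and}\quad\int_{T_z}|m-1|>4\lambda r_z.
\end{equation}
We next claim that
\begin{equation}\label{disj}
z,z'\in V\cap L,\quad d:=|y_z-y_{z'}|>10(r_z+r_{z'})\quad\Longrightarrow\quad T_z\cap T_{z'}=\emptyset.
\end{equation}
Use primes for the objects associated with $z'$. By the assumption on $L$, we have $|x_z-x_{z'}|\le d/(2C_0\lambda)$. Since $|a_k|\le C_0\lambda$, it follows that
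\begin{equation}\label{offset}
d/2\le|\ell_k(x_{z'})-y_{z'}|\le3d/2
\end{equation}
at every stage of the construction. Let $k_0$ be the least index with $r_{k_0}<100d$. Neither construction stops before $k_0$. We show by induction that
\begin{equation}\label{close}
|a_k-a_k'|\le C_2\lambda r_k,\qquad0\le k\le k_0,
\end{equation}
with $C_2$ absolute. This is clear for $k=0$. If \eqref{close} holds for some $k<k_0$, then
\[ |\ell_k-\ell_k'|\le3d/2+3C_2\lambda r_k\le r_k/2\quad\text{on }[-1,1], \]
for $\lambda_0$ small enough. Thus Lemma \ref{compat}(1) applies to $T_k$ and $T_k'$ with an absolute value of $\gamma$. It gives $|a_{k+1}-a_{k+1}'|\lesssim\lambda r_k$, with a constant independent of $C_2$, and \eqref{close} follows.

By \eqref{step} and \eqref{close}, we have $|a_z-a_{z'}|\le(C_2+4C_1)\lambda r_{k_0}\le d/12$, if $\lambda_0$ is small. Then \eqref{offset} shows that $|\ell_z-\ell_{z'}|\ge d/4>r_z+r_{z'}$ on $[-1,1]$. This proves \eqref{disj}.

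Finally, apply the $5r$-covering theorem to the closed intervals with centre $y_z$ and radius $10r_z$, $z\in V\cap L$. We obtain points $z_i$ whose intervals are disjoint, and such that the set in the statement has measure at most $100\sum_ir_{z_i}$. The parallelograms $T_{z_i}$ are disjoint by \eqref{disj}, so \eqref{stop} gives $\sum_ir_{z_i}\le\delta(Q_0)/\lambda$.
\end{proof}

\section{The gap estimate}\label{s:gap}

In this section we prove Theorem \ref{main}. The density of $\sigma$ is at most $t^{-1/2}$ on $B(1-t)$, so it suffices to show that $\sigma(U)\gtrsim t$.

We use three small absolute constants. The constant $\tau_0\le\tfrac1{10}$ is chosen so that the approximations of the circle by a parabola below are accurate. The constant $\eta\le\tfrac1{1000}$ is fixed at the end of the proof, and then $\varepsilon$ is chosen much smaller than $\eta^2$. Implicit constants never depend on $\eta$ or $\varepsilon$. Set $\tau:=\tau_0t$, and make the counter-assumption
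\begin{equation}\label{counter}
W<2,\qquad m\ge1\text{ on }\D\setminus B(1-4\tau),\qquad\sigma(U)\le\varepsilon\tau.
\end{equation}
Since $\int m\,d\sigma\le W$ and $\sigma(\D)=2$, we have
\begin{equation}\label{damage}
\int|m-1|\,d\sigma=\int(m-1)\,d\sigma+2\sigma(U)\le2\varepsilon\tau.
\end{equation}

\subsubsection*{Choosing the poles}
By \eqref{damage}, the square $Q_*:=[-\tfrac1{10},\tfrac1{10}]^2$ satisfies $\delta(Q_*)\lesssim\varepsilon\tau$. Rotate the coordinates so that $\omega_{Q_*}$ is horizontal. For $|b|<1$, write $\rho(b):=\sqrt{1-b^2}$ and
\[ Q(b):=\{|x|\le\tfrac34\rho(b),\ |y-b|\le\tfrac18\rho(b)^2\}. \]
If $|y-b|\le\rho(b)^2/8$, then $|y^2-b^2|\le\tfrac{17}{64}\rho(b)^2$, so
\begin{equation}\label{rho}
0.85\rho(b)\le\rho(y)\le\tfrac98\rho(b).
\end{equation}
Hence $Q(b)\subset\D$, and $\sigma\gtrsim1/\rho(b)$ on $Q(b)$. Since $|Q(b)|\sim\rho(b)^3$,
\begin{equation}\label{deltaQ}
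\delta(Q(b))\lesssim\frac1{\rho(b)^2}\int_{Q(b)}|m-1|\,d\sigma\lesssim\frac{\varepsilon\tau}{\rho(b)^2}.
\end{equation}
The right hand side is $\lesssim\varepsilon$ for $|b|\le1-\tau$. Note that the $Q(b)$-slope of a direction of slope $a$ is $6a/\rho(b)$.

Define $b_0:=0$, $b_{i+1}:=b_i+\rho(b_i)^2/32$ for $i\ge0$, and $b_{-i}:=-b_i$. For $i\ge0$, the ratio $(1-b_{i+1})/(1-b_i)$ lies in $[\tfrac{15}{16},\tfrac{31}{32}]$. So the numbers $\rho(b_i)$ decay geometrically, and the rectangles $Q(b_i)$ have bounded overlap.

\begin{lemma}\label{drift}
If $|b|\le1-\tau$, then the slope of $\omega_{Q(b)}$ is $O(\varepsilon\rho(b))$.
\end{lemma}

\begin{proof}
We may assume that $b\ge0$. Both $Q_*^\circ$ and $Q(0)^\circ$ contain $B(0.09)$, so the slope of $\omega_{Q(0)}$ is $O(\varepsilon\tau)$ by Lemma \ref{compat}(1). If $b\in[b_i,b_{i+1}]$, then that lemma also applies to $Q(b_i)$ and $Q(b)$, with $\gamma\sim1$. As long as the $Q(b_i)$-slope of $\omega_{Q(b_i)}$ lies in $[-1,1]$, we infer from \eqref{deltaQ} that the slopes of $\omega_{Q(b_i)}$ and $\omega_{Q(b)}$ differ by $O(\varepsilon\tau/\rho(b_i))$. By induction and summing a geometric series, the slope of $\omega_{Q(b)}$ is $O(\varepsilon\tau/\rho(b))$. This is $O(\varepsilon\rho(b))$, because $\rho(b)^2\ge\tau$. In particular, the proviso holds at every step.
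\end{proof}

We also need two rectangles inside the collar:
\[ G_\pm:=\{|x-\sqrt\tau|\le\tfrac1{10}\sqrt\tau,\ 1-3.3\tau\le\pm y\le1-1.7\tau\}. \]
In the variables $X:=x/\sqrt\tau$ and $Y:=(1-|y|)/\tau$, we have
\begin{equation}\label{depth}
(1-|z|)/\tau=Y-X^2/2+O(\tau)\in[1.05,2.95],\qquad z\in G_\pm.
\end{equation}
Thus $G_\pm\subset B(1-\tau)$, and $m\ge1$ on $G_\pm$. By \eqref{damage}, we have $\delta(G_\pm)\lesssim\varepsilon$. Lemma \ref{compat}(1) applies to $G_\pm$ and $Q(\pm(1-2.5\tau))$ with $\gamma\sim1$. Therefore, by Lemma \ref{drift}, the slope of $\omega_{G_\pm}$ is $O(\varepsilon\sqrt\tau)$. We define the \emph{poles} $e_\pm$ to be the unit vectors with
\begin{equation}\label{poles}
e_\pm\perp\omega_{G_\pm}\quad\text{and}\quad|e_\pm-(0,\pm1)|\lesssim\varepsilon\sqrt\tau.
\end{equation}
They need not be antipodal.

\subsubsection*{The test function}
The poles divide the unit circle into two arcs of lengths $2\pi a$ and $2\pi a'$, where $a+a'=1$ and $a,a'\ge\tfrac13$. Define $f$ on the unit circle as follows. At the point of the first arc at arclength $s$ from $e_+$, set $f:=a\sin(s/(2a))$. At the point of the second arc at arclength $s'$ from $e_+$, set $f:=a'\sin(s'/(2a'))$. Then $f$ is at most half of the angular distance to $\{e_+,e_-\}$, and
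\begin{equation}\label{massf}
\int_{S^1}f=4a^2+4a'^2\ge2.
\end{equation}
Moreover, by the concavity of the sine on $[0,\pi]$,
\begin{equation}\label{concave}
a\sin\frac s{2a}+a'\sin\frac{s'}{2a'}\le\sin\frac{s+s'}2.
\end{equation}

Fix a smooth function $\kappa_0\ge0$ with integral $1$ which is positive exactly on $(2,3)$. Set
\[ \kappa(R):=\tau^{-1}\kappa_0\big((1-R)/\tau\big)\quad\text{and}\quad K(s):=\int_{-\infty}^s\kappa. \]
Our test function is $\varphi:=\varphi_1+\varphi_2$, where
\[ \varphi_1(z):=\kappa(|z|)f(z/|z|)\quad\text{and}\quad\varphi_2(z):=\big(K(z\cdot e_+)+K(z\cdot e_-)\big)\sigma(z). \]

\begin{lemma}\label{phi}
The function $\varphi$ vanishes outside $\D\setminus B(1-3\tau)$, and it satisfies:
\begin{enumerate}
\item $\int\varphi\ge2$;
\item $\varphi(z)\le\sigma(z)$ for $|z|\ge1-2\tau$;
\item $\varphi(z)\lesssim\rho(y)/\tau$ for $z=(x,y)\in B(1-\tau)$;
\item $\varphi\gtrsim\tau^{-1/2}$ on $G_\pm$.
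\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{massf}, we have $\int\varphi_1\ge2\int R\kappa(R)\,dR$. Since the projections of $\sigma$ are uniform, $\int\varphi_2=2\int_{-1}^1K=2\int(1-R)\kappa(R)\,dR$. This gives (1). For (2), note that $\varphi_1(z)=0$, and that at most one of the numbers $K(z\cdot e_\pm)$ is non-zero.

If $z\in B(1-\tau)$, then $|x|\le\rho(y)$ and $\sqrt\tau\le\rho(y)$. By \eqref{poles}, it follows that $f(z/|z|)\lesssim\rho(y)$ on the support of $\varphi_1$. Also $\sigma(z)\lesssim\tau^{-1/2}\le\rho(y)/\tau$, and (3) follows.

Finally, let $z\in G_\pm$. If $Y\le2.8$, then $z\cdot e_\pm\ge1-2.9\tau$, so $\varphi_2(z)\gtrsim\tau^{-1/2}$. If $Y\ge2.8$, then $(1-|z|)/\tau\in[2.1,2.95]$ by \eqref{depth}, and $f(z/|z|)\sim\sqrt\tau$. So $\varphi_1(z)\gtrsim\tau^{-1/2}$.
\end{proof}

\subsubsection*{Good lines}
Write lines in the form $L=\{z\cdot n_\theta=p\}$, where $n_\theta=(\sin\theta,\cos\theta)$ and $\theta\in(-\pi/2,\pi/2]$. We call $L$ \emph{good} if
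\[ |p|\ge1-2\tau\quad\text{or}\quad|\theta|\le\eta\rho(p), \]
and \emph{bad} otherwise. Let $\calG$ and $\calB$ be the families of good and bad lines, so that $m=m_\calG+m_\calB$ and $W=\Lambda(\calG)+\Lambda(\calB)$.

\begin{lemma}\label{good}
We have
\[ \int_\calG\calR\varphi\,d\Lambda\le\Lambda(\calG)+C\eta\tau\big(\delta(G_+)+\delta(G_-)\big). \]
\end{lemma}

\begin{proof}
Let $L\in\calG$. If $|p|\ge1-2\tau$, then $\calR\varphi(L)\le1$ by Lemma \ref{phi}(2). By symmetry, it remains to consider the lines with $0\le p<1-2\tau$.

Write $\beta:=\arccos p$, so that $\rho(p)\le\beta$ and $\sqrt\tau\le\beta$. Let $\vartheta$ be the angle between $n_\theta$ and $e_+$. By \eqref{poles}, both $\vartheta$ and the angle between $n_\theta$ and $-e_-$ are at most $2\eta\beta$. The endpoints of the chord $L\cap\D$ make the angle $\beta$ with $n_\theta$. Hence
\begin{equation}\label{chord}
z\cdot e_+\le\cos((1-2\eta)\beta)\quad\text{and}\quad z\cdot e_-\le\tfrac12,\qquad z\in L\cap\D.
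\end{equation}
In particular, $K(z\cdot e_-)=0$ on the chord. Also, $Re_-\cdot n_\theta<p$ for all $R>0$.

For $R>p$, the line $L$ meets the circle of radius $R$ at two points $R\xi$ and $R\xi'$, which make the angle $\gamma_R:=\arccos(p/R)$ with $n_\theta$. Changing variables,
\begin{equation}\label{coarea}
\calR\varphi_1(L)=\int_p^1\kappa(R)F(R)\,dR,\qquad F(R):=\frac{f(\xi)+f(\xi')}{\sin\gamma_R}.
\end{equation}
If $R\cos\vartheta>p$, then $L$ separates $Re_+$ from $Re_-$. So $\xi$ and $\xi'$ lie on different arcs, and their arclength parameters satisfy $s+s'=2\gamma_R$. By \eqref{concave},
\begin{equation}\label{F}
F(R)\le1\quad\text{whenever }R\cos\vartheta>p.
\end{equation}

\emph{Case $p<1-3.05\tau$.} We have
\[ 1-\cos((1-2\eta)\beta)\ge(1-2\eta)^2(1-\cos\beta)>3\tau. \]
By \eqref{chord}, the line $L$ misses the cap $\{z\in\D:z\cdot e_+\ge1-3\tau\}$, so $\calR\varphi_2(L)=0$. The cap is convex, and it contains $e_+$, which satisfies $e_+\cdot n_\theta=\cos\vartheta>p$. Hence $R\cos\vartheta>p$ for all $R\in[1-3\tau,1]$. Now \eqref{coarea} and \eqref{F} give $\calR\varphi(L)\le1$.

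\emph{Case $1-3.05\tau\le p<1-2\tau$.} Denote the family of these good lines by $\calL$. For $L\in\calL$, we have $\rho(p)\sim\sqrt\tau$ and $\vartheta\lesssim\eta\sqrt\tau$. The density $\sigma$ defines a probability measure on the chord $L\cap\D$, symmetric about the midpoint. With respect to this measure, $z\cdot e_+$ has mean $p\cos\vartheta\le p$, and it deviates from the mean by at most $\rho(p)\vartheta$. Since $K$ is increasing and $|K''|\lesssim\tau^{-2}$, Taylor's formula gives
\[ \calR\varphi_2(L)\le K(p)+C\vartheta^2/\tau. \]
If $p<R\le p/\cos\vartheta$, then $\gamma_R\le\vartheta$. So $\xi$ and $\xi'$ are within the angle $2\vartheta$ of $e_+$, and $f(\xi)+f(\xi')\le2\vartheta$. Also $\sin\gamma_R\ge\sqrt{R-p}$. Combining this with \eqref{coarea} and \eqref{F},
\[ \calR\varphi_1(L)\le1-K(p)+\frac{C\vartheta}\tau\int_p^{p/\cos\vartheta}\frac{dR}{\sqrt{R-p}}\le1-K(p)+C\vartheta^2/\tau. \]
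Altogether,
\begin{equation}\label{excess}
\calR\varphi(L)\le1+C\vartheta^2/\tau,\qquad L\in\calL.
\end{equation}

It remains to integrate the error. On the part of $L\in\calL$ with $|x|\le1.1\sqrt\tau$, we have $|y-p|\le\tau/100$. So $L$ crosses $G_+^\circ$ from side to side, in a segment of length $\sim\sqrt\tau$. Since $e_+\perp\omega_{G_+}$, the direction of $L$ makes a $\angle_{G_+}$-angle comparable to $\vartheta/\sqrt\tau$ with $\omega_{G_+}$. As $|G_+|\sim\tau^{3/2}$, Proposition \ref{rigid} and \eqref{fubini} yield
\[ \Lambda(\{L\in\calL:\vartheta>s\sqrt\tau\})\lesssim\tau\delta(G_+)/s,\qquad s>0. \]
The set on the left is empty for $s\ge C\eta$. Therefore
\[ \int_\calL\frac{\vartheta^2}\tau\,d\Lambda\lesssim\int_0^{C\eta}s\cdot\frac{\tau\delta(G_+)}s\,ds\lesssim\eta\tau\delta(G_+). \]
Together with \eqref{excess}, this completes the proof.
\end{proof}

\subsubsection*{Bad lines}
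The integral of $\varphi$ over a bad line may be large. However, we only need to count the part which is not already covered by good lines. Let
\[ V:=\{z\in B(1-\tau):m_\calG(z)=0\}\quad\text{and}\quad E:=V\cup(\D\setminus B(1-\tau)). \]

\begin{lemma}\label{bad}
If $L\in\calB$, then $\calR(\varphi\1_E)(L)\le\tfrac23+C\varepsilon/\eta^2$.
\end{lemma}

\begin{proof}
Since $|p|<1-2\tau$, we have $1-(1-\tau)^2\le\tfrac34(1-p^2)$. By Lemma \ref{phi}(2), the part of $L$ outside $B(1-\tau)$ contributes at most
\[ \frac2\pi\arccos\sqrt{\frac{(1-\tau)^2-p^2}{1-p^2}}\le\frac2\pi\arccos\frac12=\frac23. \]

To estimate the contribution of $V$, we first observe that
\begin{equation}\label{flat}
\text{a line through $(x,y)\in B(1-\tau)$ with $|\text{slope}|\le\eta\rho(y)/2$ is good.}
\end{equation}
Indeed, the parameters $\theta',p'$ of such a line satisfy $|\theta'|\le\eta\rho(y)/2$ and
\[ |p'-y|\le|x||\theta'|+\theta'^2/2\le\eta\rho(y)^2. \]
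Hence $\rho(p')\ge\rho(y)/2$, and $|\theta'|\le\eta\rho(p')$.

The intervals $I_i:=\{|y-b_i|\le\rho(b_i)^2/32\}$ with $|b_i|\le1-\tau$ cover $[-1+\tau,1-\tau]$. Fix such an index $i$. Write $\rho_i:=\rho(b_i)$ and $V_i:=\{(x,y)\in V:y\in I_i\}$, and assume that $L$ meets $V_i$. Apply the affine map
\[ (x,y)\mapsto\Big(\frac{4x}{3\rho_i},\frac{8(y-b_i)}{\rho_i^2}\Big), \]
which sends $Q(b_i)$ to $Q_0$, and multiplies slopes by $6/\rho_i$. By \eqref{rho}, the image of $V_i$ lies in $[-2,2]\times[-\tfrac14,\tfrac14]$. By \eqref{rho} and \eqref{flat}, it meets no plank whose new slope lies in $[-\eta,\eta]$. For the same reason, the new slope of the bad line $L$ has absolute value at least $2\eta$.

We may now use Proposition \ref{gaps} with $\lambda:=\eta/C_0$. Its remaining hypotheses follow from \eqref{deltaQ} and Lemma \ref{drift}, if $\eta\le C_0\lambda_0$ and $\varepsilon$ is much smaller than $\eta$. In the original coordinates, we find that the projection of $V_i\cap L$ to the $y$-axis has length
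\[ \lesssim\frac{\rho_i^2\,\delta(Q(b_i))}\eta\lesssim\frac1\eta\int_{Q(b_i)}|m-1|\,d\sigma. \]
We have $|\sin\theta|\gtrsim\eta\rho_i$, and $\varphi\lesssim\rho_i/\tau$ on $V_i$ by Lemma \ref{phi}(3). Consequently,
\[ \int_{V_i\cap L}\varphi\,d\mathcal H^1\lesssim\frac1{\eta^2\tau}\int_{Q(b_i)}|m-1|\,d\sigma. \]
The lemma follows by summing over $i$, using \eqref{damage} and the bounded overlap of the rectangles $Q(b_i)$.
\end{proof}

We can now combine the estimates for good and bad lines.

\begin{proof}[Proof of Theorem \ref{main}]
Assume \eqref{counter}. Then $m\ge1$ wherever $\varphi>0$, and at such points
\[ 1+\1_{B(1-\tau)}(m_\calG-1)_+\le m_\calG+\1_E\,m_\calB. \]
Indeed, this is an equality on $B(1-\tau)\setminus V$, and it reads $1\le m$ on $E$. Write
\[ \Gamma:=\int_{B(1-\tau)}(m_\calG-1)_+\,\varphi\,dz. \]
Integrate against $\varphi$, and use \eqref{fubini} together with Lemmas \ref{phi}(1), \ref{good} and \ref{bad}. The result is
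\begin{equation}\label{final}
2+\Gamma\le\Lambda(\calG)+C\eta\tau\big(\delta(G_+)+\delta(G_-)\big)+\Big(\frac23+\frac{C\varepsilon}{\eta^2}\Big)\Lambda(\calB).
\end{equation}

The rectangles $G_\pm$ are covered by the planks, so $|m-1|\le(m_\calG-1)_++m_\calB$ on $G_\pm$. They lie in $B(1-\tau)$, and have diameter $\lesssim\sqrt\tau$. By Lemma \ref{phi}(4) and \eqref{fubini},
\[ \tau\delta(G_\pm)\sim\tau^{-1/2}\int_{G_\pm}|m-1|\,dz\lesssim\Gamma+\Lambda(\calB). \]
Fix $\eta$ so small that the middle term on the right hand side of \eqref{final} is at most $(\Gamma+\Lambda(\calB))/6$. Then fix $\varepsilon$ so small that $C\varepsilon/\eta^2\le\tfrac16$. Now \eqref{final} implies
\[ 2\le\Lambda(\calG)+\Lambda(\calB)=W, \]
which contradicts \eqref{counter}. Hence $\sigma(U)>\varepsilon\tau_0t$, as required.
\end{proof}

\section{Application to discs with holes}\label{s:appl}

\begin{proof}[Proof of Corollary \ref{holes}]
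Let $c_0$ be the constant in Theorem \ref{main}, and assume that $|H|\le c_0t^{3/2}/2$. Suppose that a finite or countable family of planks of total width less than $2$ covers $\D\setminus H$. Widen the planks slightly, so that their interiors cover $\D\setminus H$ and the total width remains below $2$. Finitely many of them cover the compact collar $\D\setminus B(1-t)$. After adding finitely many more, the uncovered part of $\D$ has area less than $c_0t^{3/2}$. This contradicts Theorem \ref{main}.
\end{proof}

Corollary \ref{annulus} follows by taking $t=\tfrac12$ and $H=B(r)$, with $r>0$ sufficiently small.

\end{document}
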